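\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{mthm}[thm]{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divi}{div}
\newcommand{\Ab}{\mathcal A}
\newcommand{\MH}{\mathbb H}
\newcommand{\MZ}{\mathbb Z}
\newcommand{\MQ}{\mathbb Q}
\newcommand{\MP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\eps}{\varepsilon}
\newcommand{\hvol}[1]{\widehat{\vol}(\overline{\Ab}_{#1})}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfq}{\mathsf q}
\newcommand{\sfn}{\mathsf n}

\title[An arithmetic Riemann--Roch formula]{An arithmetic Riemann--Roch formula for the moduli space of abelian surfaces}
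\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Jung and von Pippich computed the arithmetic volume of $\overline{\Ab}_2$ up to rational multiples of $\log2$ and $\log3$. We refine their formula to an exact identity of Riemann--Roch type. It relates covolumes of lattices of Siegel cusp forms to analytic torsion on the non-compact orbifold $\Ab_2$, and its leading coefficient is the arithmetic volume, in which the terms at $2$ and $3$ vanish. The next coefficient is computed as well, and the identity extends to $\Ab_g$ for all $g\geq2$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Arithmetic volumes}
Let $\Ab_g$ be the moduli space of principally polarized abelian varieties of dimension $g$, and put $d=g(g+1)/2$. The arithmetic volume $\hvol g$ is the top arithmetic self-intersection number, in the sense of Burgos, Kramer and K\"uhn \cite{bkk}, of the Hodge bundle $\overline\omega$ with its Petersson metric. Write $z_j=\zeta'(-j)/\zeta(-j)$. K\"uhn \cite{kuehn} and, independently, Bost found $\hvol1=\zeta(-1)(z_1+\frac12)$. Using an integral evaluated by Kudla \cite{kudla}, Jung and von Pippich \cite{jvp} proved
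\begin{equation}\label{eq_jvp}
\hvol2=\zeta(-3)\zeta(-1)\Bigl(2z_3+2z_1+\frac{17}6\Bigr)+c_2\log2+c_3\log3
\end{equation}
with undetermined $c_2,c_3\in\MQ$; see also H\"ormann \cite{hoermann}.

An arithmetic volume should be the leading term of a Riemann--Roch formula. For metrics with logarithmic singularities, Berman and Freixas \cite{bf} showed that it governs the logarithmic covolume of the lattice of cusp forms of weight $k$ up to $o(k^{d+1})$. For smooth metrics on projective varieties, the theorem of Gillet and Soul\'e \cite{gs} replaces such an asymptotic statement by an identity involving analytic torsion. Identities of this kind for non-compact modular curves are due to Freixas \cite{freixas} and to Freixas and von Pippich \cite{fvp}. In higher rank, Matz and M\"uller \cite{mm} have studied analytic torsion by means of Arthur's trace formula.

\subsection{Main result}
We prove an exact identity for $\Ab_2$, in level one and over $\MZ$. Let $\nu$ be the non-trivial character of $\Sp_4(\MZ)$. For $\varrho\in\{1,\nu\}$, choose a basis $(e_i)$ of the lattice of cusp forms of weight $k$ and character $\varrho$ with integral Fourier coefficients, and put
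\[
\widehat\chi(k,\varrho)=-\tfrac12\log\det\bigl(\langle e_i,e_j\rangle_{L^2}\bigr).
\]
For the invariant metrics, the Dolbeault Laplacians of $\omega^k\otimes\nu$ have discrete spectrum and a Ray--Singer torsion $T(k,\nu)$. We show (see Theorem \ref{thm_main}) that $c_2=c_3=0$, and that for all sufficiently large $k$
\begin{equation}\label{eq_main}
\begin{split}
\widehat\chi(k,\nu)+\frac12T(k,\nu)={}&\frac{\zeta(-3)\zeta(-1)}{24}\Bigl(2z_3+2z_1+\frac{17}6\Bigr)\Bigl(k-\frac32\Bigr)^4\\
&+\frac{(-1)^k(150z_1+75-70\log2)-\log2}{34560}\,k^3+a_2k^2+a_1k+a_0,
\end{split}
\end{equation}
where $a_0,a_1,a_2$ are periodic in $k$. There is no error term.

For the trivial character there is continuous spectrum. We remove it by a confining weight, which is afterwards sent to zero. This yields, for every $g\geq2$, an exact formula for the $d$-th difference of $\widehat\chi(k,1)$.

The vanishing of $c_2$ and $c_3$ follows quickly from the formulas of Kudla and K\"uhn. The main work is Theorem \ref{thm_complex}: for complete intersections of codimension at least $\dim\Ab_{g-1}+2$, the immersion formula of Bismut and Lebeau \cite{bl} holds on $\Ab_g$ without any contribution from the boundary. For compact orbifolds that formula is due to Ma \cite{ma}. We borrow the two-parameter deformation of \cite{bgs1,bl} and Getzler's filtration by Clifford degree \cite{bgv}. Applied to the spinor and the Koszul variables together, the filtration gives enough cancellation to dispose of all cusps at once.

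Our result falls short of a complete Riemann--Roch theorem in two respects. We do not determine $a_0,a_1,a_2$, to which the boundary is expected to contribute. For the trivial character, we do not compare our regularization with the one by truncation in \cite{mm}.

\subsection{Outline of the article}
Section 2 fixes the notation. Section 3 computes the heights of $\overline\Ab_2$ and of two Humbert surfaces. In Section 4, we show that the boundary does not affect certain heat supertraces at small time (see Proposition \ref{prop_heat}). In Section 5, we deduce the immersion formula (see Theorem \ref{thm_complex}). Section 6 adds the finite places and proves the main result (see Theorem \ref{thm_main}).

\section{Background material}
In this section, we introduce the moduli space, the modular forms and the operators that we use. Throughout, $g\geq2$ and $\ddc=\frac i{2\pi}\partial\bar\partial$. The letters $c,C$ denote positive constants that may change from line to line.

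\subsection{The moduli space}
Let $\Gamma=\Sp_{2g}(\MZ)$, and let $X=\Gamma\backslash\MH_g$ be the orbifold defined by the action of $\Gamma/\{\pm1\}$. The Petersson norm of a form of weight $k$ at $\tau=x+iy$ is given by $\|f\|^2=|f|^2\det(4\pi y)^k$. We take $\lambda=c_1(\overline\omega)$ as K\"ahler form, with the conventions of \cite{gs}: the volume form is $\lambda^d/d!$, and the $\dd\xi_j$ are orthonormal at a point where $\lambda=\frac i{2\pi}\sum\dd\xi_j\wedge\dd\bar\xi_j$. Put $\vol(\Ab_g)=\int_X\lambda^d$. This equals $1/12$ in genus one and $1/1440=-\zeta(-3)\zeta(-1)$ in genus two.

The Kodaira--Spencer isomorphism $\omega^{g+1}\cong\Omega^d$ is defined over $\MZ$ \cite{fc}. It is multiplication by $\bigwedge_{i\leq j}2\pi\sqrt{-1}\,\dd\tau_{ij}$, and evaluation at $y=1$ shows
\begin{equation}\label{eq_ks}
\Bigl\|\bigwedge\nolimits_{i\leq j}2\pi\sqrt{-1}\,\dd\tau_{ij}\Bigr\|^2=2^{g-d}\det(4\pi y)^{g+1}.
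\end{equation}

For $\sigma\in\Sp_{2g}(\MQ)$ of finite order, let $d_\sigma$ be the dimension of its fixed set $\MH_g^\sigma$. Let $X_\sigma$ be the quotient stack of this set by the centralizer of $\sigma$ in $\Gamma/\{\pm1\}$; it has finite volume. The eigenvalues of $\sigma$ on the tangent space are of the form $\zeta_i\zeta_j$ with $i\leq j$. If $\zeta_1\neq\zeta_2$, then for each $j$ one of $\zeta_1\zeta_j$, $\zeta_2\zeta_j$ differs from $1$. Hence
\begin{equation}\label{eq_dsigma}
d_\sigma\leq d-g+1\qquad(\sigma\neq\pm1).
\end{equation}
The symbol $\sum_\sigma$ denotes the finite sum over the conjugacy classes of finite order in $\Gamma/\{\pm1\}$, the identity included.

Write $y={}^tn\operatorname{diag}(y_1,\dots,y_g)\,n$ with $n$ upper unitriangular. We fix a Siegel set $\mathfrak S$ that covers $X$. It does so with finite multiplicity, and on it $1\ll y_1\ll\dots\ll y_g$. The positive roots take the values $y_i$, $(y_iy_j)^{1/2}$ and $(y_j/y_i)^{1/2}$ for $i<j$.

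\subsection{Siegel modular forms}\label{sect_forms}
The minimal compactification $\mathcal X$ of $\Ab_g$ over $\MZ$ is the Proj of the ring of modular forms with integral Fourier coefficients. It is normal and projective with irreducible fibres \cite[Chapters IV and V]{fc}. Put $X^*=\mathcal X(\mathbb C)$.

Let $M$ be the exponent of $\Sp_{2g}(\MZ/3\MZ)$. Let $w$ be a multiple of $M$ such that $L=\omega^w$ is a very ample line bundle on $\mathcal X$. A basis $f_0,\dots,f_n$ of the forms of weight $w$ embeds $X^*$ into $\MP^n$, and we put
\[
R=\sum\nolimits_i\|f_i\|^2 .
\]
The $f_i$ are bounded within bounded distance of $\mathfrak S$. Since they have no common zero on $X^*$, we have $\sum|f_i|^2\gg1$ on $\mathfrak S$. Thus $R\asymp\det(y)^w$ on $\mathfrak S$. By Cauchy's estimates, all covariant derivatives of positive order of $\log R$ and of the map $X\to\MP^n$ are bounded. The Fourier expansion gives
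\begin{equation}\label{eq_dR}
\partial\log R/\partial y_{gg}=w/y_g+O(e^{-cy_g})\qquad\text{on }\mathfrak S.
\end{equation}
We fix $0<b\leq1/(2g^2w)$ so small that $R^{4(d+1)b}$ is integrable on every $X_\sigma$ occurring in $\sum_\sigma$. This is possible by reduction theory. Since these spaces are complete, Stokes' theorem holds on them for integrable forms with integrable differential.

\begin{lem}\label{lem_forms}
For a suitable $w$, there are integral forms $F_1,\dots,F_d$ of weight $w$ whose zero scheme $\mathcal Z\subset\mathcal X$ is finite and flat over $\MZ$, has reduced generic fibre, and lies in the open set $\mathcal U$ of principally polarized abelian varieties with automorphism group $\{\pm1\}$.
\end{lem}
\begin{proof}
The set $\mathcal U$ is smooth over $\MZ$. It meets every fibre, by \cite{poonen} and Torelli's theorem. So in a large and divisible weight, the lattice of integral forms vanishing on $\mathcal X\setminus\mathcal U$ is non-zero modulo every prime. It therefore contains a form $P$ with coprime coefficients. The fibres of $\{P=0\}$ have dimension $d-1$.

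On a projective $\MZ$-scheme with fibres of dimension at most $d-1$, some power of a given ample bundle has $d$ sections without common zero \cite[Theorem 1.2 and Section 3.2]{cmpt}. Apply this to $\{P=0\}$, and lift high powers of the sections to forms $F_i$. Then $\mathcal Z$ is proper and lies in the affine set $\{P\neq0\}\subset\mathcal U$, so it is finite. As a complete intersection in $\mathcal U$, it is flat. By Bertini's theorem, adding general multiples of $P$ to the $F_i$ makes its generic fibre reduced.
\end{proof}

For $g=2$, let $\vartheta$ be the product of the ten even theta constants. The form $\chi_5=2^{-6}\vartheta$ has character $\nu$. It has coprime integral coefficients, and so do $\chi_{10}=\chi_5^2$ and Igusa's suitably normalized form $\chi_{35}$ \cite{gn,igusa}. Let $\mathcal H_1,\mathcal H_4\subset\mathcal X$ be the closures of the Humbert surfaces $H_1=\{\tau_{12}=0\}$ and $H_4=\{\tau_{11}=\tau_{22}\}$. A form with coprime coefficients vanishes on no fibre, so the classical formulas
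\begin{equation}\label{eq_div}
\divi(\chi_{10})=\mathcal H_1,\qquad\divi(\chi_{35}^2)=\mathcal H_1+\mathcal H_4
\end{equation}
hold on $\mathcal X$.

\subsection{The arithmetic volume}
Let $\|\cdot\|_0$ be a metric on $L$ that is the restriction of a smooth metric on $\mathcal O_{\MP^n}(1)$, and write $\|\cdot\|^2=e^\eta\|\cdot\|_0^2$. Then $\eta-\log R$ extends smoothly to $\MP^n$. For $0\leq r\leq1$, let $\kappa_r=\kappa_0-r\,\ddc\eta$ be the Chern form of $e^{r\eta}\|\cdot\|_0^2$, so that $\kappa_1=w\lambda$.

Let $\mathcal Y\subset\mathcal X$ be a horizontal subvariety of relative dimension $m$ that is not contained in the boundary. Its height with respect to $\overline\omega$ is given by
\begin{equation}\label{eq_height}
w^{m+1}h(\mathcal Y)=h_{(L,\|\cdot\|_0)}(\mathcal Y)-\frac{m+1}2\int_0^1\!\!\int_{\mathcal Y(\mathbb C)\cap X}\eta\,\kappa_r^m\,\dd r.
\end{equation}
This is the height of \cite{bkk}, cf.\ \cite{bf}, and $\hvol g=h(\mathcal X)$.

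\begin{lem}\label{lem_induction}
Let $f$ be a form of weight $k$ with coprime integral coefficients such that $\log\|f\|$ is integrable. Then $k\,\hvol g=h(\divi f)-\int_X\log\|f\|\,\lambda^d$.
\end{lem}
\begin{proof}
Replace $\eta$ by $j\beta(\eta/j)$, where $\beta$ is smooth, $\beta(s)=s$ for $s\leq1$, and $\beta$ is constant for $s\geq2$. The resulting metrics are smooth on a toroidal compactification in level $3$, so the formula holds for them. Their Chern forms are bounded uniformly in $j$ with respect to $\lambda$. Let $j\to\infty$ and use dominated convergence.
\end{proof}

\subsection{Analytic torsion}\label{sect_torsion}
Let $k\in\MZ$, and let $\varrho$ be a unitary representation of a congruence quotient of $\Gamma$, such that $-1$ acts trivially on $E=\omega^k\otimes\varrho$. We multiply the squared Petersson norm on $E$ by $e^W$, and consider two cases.
\begin{itemize}
\item[(a)] $W=0$, and $\varrho$ is \emph{cuspidal}: it has no non-zero vector fixed by $U(\MZ)$, for the unipotent radical $U$ of any proper rational parabolic subgroup.
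\item[(b)] $W=\eps R^b$ with $0<\eps\leq1$, and $\varrho=1$.
\end{itemize}
The character $\nu$ is cuspidal, since $\chi_5$ changes sign under $\tau_{22}\mapsto\tau_{22}+1$.

Fix $N$ with $d-g+2\leq N\leq d$. Let $F=(F_1,\dots,F_N)$ be forms of weight $w$ that vanish transversally along a subvariety $Z\subset X^*$ avoiding the boundary and the orbifold points. By \eqref{eq_dsigma}, this holds for general $F$. We choose $\|\cdot\|_0$ such that $\kappa_0$ is K\"ahler on $X^*$ and $\eta=0$ near $Z$. For instance, take as its potential relative to the Fubini--Study metric a regularized maximum of $-\log R$ and $C+\frac12\log(\sum\|F_i\|^2/R)$.

The Koszul complex $\mathcal K^p=\Lambda^p(L^{\oplus N})$, with $\mathcal K^p$ in degree $p-N$ and differential $F\wedge$, resolves $L^N|_Z$. The complex $E\otimes\mathcal K$ represents the virtual bundle
\[
\xi=E\otimes(L-1)^N.
\]
On $(0,q)$-forms with values in $E\otimes\mathcal K^p$, let $\sfq$ and $\sfp$ denote multiplication by $q$ and $p$. Supertraces refer to the total degree $\sfn=\sfq+\sfp-N$. We write $D$ for the sum of $\bar\partial+uF\wedge$ and its adjoint, where the factors $L$ in $\mathcal K$ carry the metric $e^{r\eta}\|\cdot\|_0^2$. We only consider the parameters
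\[
(u=0,\ 0\leq r\leq1)\qquad\text{and}\qquad(u\geq0,\ r=0).
\]
For $r=0$, the operator $V=F\wedge+(F\wedge)^*$ is bounded with all its derivatives, and $V^2=\sum\|F_i\|_0^2$.

For $(u,r)=(0,1)$, the \emph{analytic torsion} $T(\xi)$ is the derivative at $s=0$ of $\Str(\sfq\,(D^2)^{-s})$, the kernel being omitted. The \emph{Quillen metric} on the determinant $\det H(\xi)$ of the $L^2$-cohomology is $\|\cdot\|_Q^2=e^{-T(\xi)}\|\cdot\|^2_{L^2}$. In case (a), we define $T(k,\varrho)$ in the same way from $E$ alone. Section 4 shows that these definitions make sense. With $\Delta_wf(k)=f(k+w)-f(k)$, we then have $T(\xi)=\Delta_w^NT(k,\varrho)$ in case (a).

\section{The heights of the Humbert surfaces}
In this section, we compute the three heights that enter the formula for $g=2$.

\begin{prop}\label{prop_heights}
We have $\hvol2=\zeta(-3)\zeta(-1)(2z_3+2z_1+\frac{17}6)$, and
\[
h(\mathcal H_1)=-\frac1{48}\Bigl(z_1+\frac12\Bigr),\qquad h(\mathcal H_4)=6\,h(\mathcal H_1)+\frac7{144}\log2.
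\]
\end{prop}
\begin{proof}
The product map $\overline\Ab_1\times\overline\Ab_1\to\mathcal H_1$ has degree $2$ and pulls $\overline\omega$ back to $\overline\omega\boxtimes\overline\omega$. Multilinearity gives $2h(\mathcal H_1)=6\cdot\frac1{12}\cdot\hvol1$, cf.\ \cite[Section 7]{bkk}. K\"uhn's formula now yields $h(\mathcal H_1)$.

Kudla \cite[Introduction and Section 5]{kudla} proved that the mean of $-\log(|\vartheta|^2\det(y)^5)$ over $X$ is
\[
10\Bigl(-\frac43-2z_3+z_1+\frac32\log2+\log\pi\Bigr)-7\log2.
\]
We have $\log\|\chi_{10}\|=\log(|\vartheta|^2\det(y)^5)-12\log2+10\log4\pi$. So the mean of $\log\|\chi_{10}\|$ is $I=10(\frac43+2z_3-z_1)$. Lemma \ref{lem_induction} and \eqref{eq_div} give $10\,\hvol2=h(\mathcal H_1)-I/1440$, which is the asserted value.

Let $\gamma_1,\dots,\gamma_{15}$ be the upper triangular representatives of the Hecke correspondence $T(2)$. By Gritsenko and Nikulin \cite{gn}, the product $\prod_j\chi_{10}(\gamma_j\tau)$ is a constant multiple of $\chi_{10}^8\chi_{35}^2$. All factors have coprime integral coefficients, so the constant is $\pm1$. The ratio $\det\operatorname{Im}(\gamma_j\tau)/\det y$ equals $4$, $1$ and $1/4$ for one, six and eight values of $j$, respectively. Taking means, we find that the mean $I'$ of $\log\|\chi_{35}^2\|$ satisfies $15I=8I+I'-70\log2$. By Lemma \ref{lem_induction},
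\[
h(\mathcal H_1)+h(\mathcal H_4)=70\,\hvol2+\frac{I'}{1440}=7h(\mathcal H_1)+\frac{70}{1440}\log2.\qedhere
\]
\end{proof}

\section{The heat kernel near the boundary}
In this section, we first show that the heat kernel decays in the cusps. We then estimate the contribution of the elements of infinite order in $\Gamma$. Here $\|f\|$ denotes the $L^2$-norm.

\begin{lem}\label{lem_confine}
For $u=0$ we have $D^2\geq cR^{2b}-C$, uniformly in $r$. Suppose that $k$ is large and, in case {\rm(b)}, that $\eps\leq\eps_0(k)$. Then the $L^2$-cohomology of $E$ is the space of cusp forms, placed in degree $0$.
\end{lem}
\begin{proof}
By the Weitzenb\"ock formula, $D^2=c\nabla^*\nabla+O(1+W)$. So it suffices to prove the inequality for $\nabla^*\nabla$.

In case (a), let $\tau\in\mathfrak S$. The largest value $m$ of a simple root at $\tau$ satisfies $m\gg y_g^{1/2g}\gg R^b$. Let $U$ be the unipotent radical of the corresponding maximal parabolic subgroup, and view a section $f$ as a function on $\Sp_{2g}(\mathbb R)$. It has mean zero along the orbit of the compact manifold $(U(\MZ)\cap\ker\varrho)\backslash U(\mathbb R)$. Its derivatives along this manifold are $O(m^{-1}(|\nabla f|+|f|))$. The Poincar\'e inequality, integrated over $\mathfrak S$, gives $\|R^bf\|\ll\|\nabla f\|+\|f\|$.

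In case (b), consider the closed loops along which only $x_{gg}$ varies. They have length $\asymp1/y_g$. By \eqref{eq_dR}, the covariant derivative along them is, in a unitary frame,
\[
\frac{\partial}{\partial x_{gg}}-i\,\frac{k+bwW+O(1)}{2y_g},
\]
and $W\ll y_g^{1/2}$. Expand $f$ in a Fourier series in $x_{gg}$. For $f$ supported in $\{R\geq R_0(k)\}$, we get
\begin{equation}\label{eq_loop}
\|(k+bwW)f\|\ll\|\nabla f\|+\|f\|,
\end{equation}
with a constant independent of $k$ and $\eps$. This proves the first claim.

In case (a), the Bochner--Kodaira inequality shows that the higher cohomology vanishes for $k>g+1$. In case (b), let $k$ be large. The curvature term for $E$ is $O(k+W)$, so by \eqref{eq_loop} its Laplacian is at least $ck^2$ on $\{R\geq R_0(k)\}$. On forms of positive degree supported in $\{W\leq1\}$, it is at least $k-C$ by Bochner--Kodaira. For small $\eps$, these two sets carry a partition of unity with bounded gradient, so the Laplacian is positive in positive degree. Finally, holomorphic $L^2$-sections are cusp forms, and cusp forms are $O(e^{-cy_g})$ on $\mathfrak S$, hence in $L^2$.
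\end{proof}

\begin{lem}\label{lem_decay}
Put $\Pi=u+R^b$. Let $\Omega$ be the complement of a fixed neighbourhood of $Z$; if $u\leq1$, we allow $\Omega=X$. For all $j\geq0$, $0<t\leq1$ and $x\in\Omega$, we have, uniformly in $u$ and $r$,
\begin{gather}
\|\Pi^jf\|_{L^2(\Omega)}\ll_j\|(1+D^2)^{j/2}f\|,\label{eq_agmon}\\
|e^{-tD^2}(x,x)|\ll_j(\Pi/t)^C(\sqrt t\,\Pi)^{-j},\qquad\Tr e^{-tD^2}\ll((1+u)/t)^C.\label{eq_diag}
\end{gather}
In particular, $D$ has discrete spectrum. The intersection of the domains of its powers is the space $\mathcal S$ of smooth forms all of whose covariant derivatives are $O(R^{-\infty})$, and does not depend on $u$ or $r$.
\end{lem}
\begin{proof}
The parameter $u$ adds $u^2V^2+O(u)$ to $D^2$, and $V^2\geq c$ away from $Z$. By Lemma \ref{lem_confine}, we have $\|\Pi f\|\ll\|Df\|+\|f\|$ for $f$ supported away from $Z$. Apply this to $\psi\Pi^{j-1}f$ with nested cut-off functions $\psi$, first truncating the factor $\Pi^{j-1}$. As $|\dd\Pi|\ll\Pi$, induction on $j$ gives \eqref{eq_agmon}.

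On a small ball $B$ of fixed radius about $x$, the coefficients of $D$ and their derivatives are $O(\Pi(x))$. The corresponding ball in $\MH_g$ covers $B$ at most $O(R(x)^C)$ times. Elliptic regularity gives
\begin{equation}\label{eq_elliptic}
|f(x)|\ll\Pi(x)^C\sum\nolimits_{i\leq d+1}\|D^if\|_{L^2(B)},
\end{equation}
and similar bounds for the derivatives of $f$. Together with \eqref{eq_agmon} and the spectral theorem, this gives the remaining claims.
\end{proof}

\begin{lem}\label{lem_count}
Let $\ell>0$ be small, and let $\gamma\in\Gamma$ satisfy $\dist(x,\gamma x)\leq\ell$. The semisimple part $\sigma$ of $\gamma$ satisfies $\sigma^M=1$ and lies in one of finitely many $\Gamma$-conjugacy classes. The unipotent part is $1+O(\ell)$ in a frame at $x$.

Let $n_\sigma(x)$ be the number of such $\gamma$ of infinite order with semisimple part conjugate to $\sigma$. For fixed $A>0$,
\[
\int_{R\leq\ell^{-A}}n_\sigma\,\lambda^d\ll|\log\ell|^g\cdot
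\begin{cases}\ell^g&\text{if }\sigma=\pm1,\\ \ell^{2(d-d_\sigma)+1}&\text{otherwise.}\end{cases}
\]
\end{lem}
\begin{proof}
The eigenvalues of $\gamma$ are algebraic integers of bounded degree close to the unit circle, hence roots of unity. As $\gamma^M\equiv1\bmod3$, this power is unipotent. In the Hilbert--Schmidt norm attached to $x$, it follows that
\[
|\gamma^M-1|^2=|\gamma^M|^2-2g=O(\ell^2).
\]
So the unipotent part $\exp(M^{-1}\log\gamma^M)$ is $1+O(\ell)$ and has bounded denominators. Then $\sigma$ has bounded denominators too, which leaves finitely many classes \cite[Theorem 6.9]{bhc}. Moreover, $\dist(x,\MH_g^\sigma)\ll\ell$.

Unfold the integral and integrate in the directions normal to $\MH_g^\sigma$. This bounds it by $\ell^{2(d-d_\sigma)}$ times an integral over $X_\sigma$. The new integrand counts the non-zero elements $\log\gamma^M$ that are $O(\ell)$ in the frame at the given point. These lie in a fixed lattice in the Lie algebra of the centralizer of $\sigma$.

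Work on a Siegel set of the centralizer, with torus coordinate $a$. The component of $\log\gamma^M$ of weight $\alpha$ is $O(\ell a^\alpha)$, so it vanishes unless $\alpha>0$. Hence the count is $\ll\prod_{\alpha>0}(1+\ell a^\alpha)$, roots being repeated by multiplicity, and it is zero unless some $a^\alpha\gg1/\ell$. The measure is $\prod a^{-\alpha}\,\dd^\times a$. Each root space contains the logarithm of a non-trivial element of $\Gamma$, so $a^\alpha\ll y_g\ll R$, and $\log a$ ranges over a set of volume $O(|\log\ell|^g)$. It remains to bound
\[
\prod\nolimits_{\alpha>0}(a^{-\alpha}+\ell).
\]
All factors are bounded and one is $O(\ell)$, which settles the second case. If $\sigma=\pm1$, then $y_g\gg1/\ell$. So $y_g^{-1}+\ell\ll\ell$, and for each $i<g$
\[
\bigl((y_iy_g)^{-1/2}+\ell\bigr)\bigl((y_i/y_g)^{1/2}+\ell\bigr)\ll\ell.\qedhere
\]
\end{proof}

From now on, $\delta>0$ is small, and we put $\ell=t^{1/2-\delta}$ and $v=u\sqrt t$. Let $K_t$ be the heat kernel of $D^2$ on $\MH_g$.

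\begin{lem}\label{lem_cancel}
Suppose that $\Pi(x)\ll t^{-1/2-\delta}$ and $\dist(x,\gamma x)\leq\ell$, and let $\sigma$ be the semisimple part of $\gamma$. For $\alpha\in\{\sfp,\sfq\}$, we have
\[
\bigl|\Str\bigl(\alpha\,\gamma^{-1}K_t(\gamma x,x)\bigr)\bigr|\ll t^{-d+(d_\sigma+N-1)/2-C\delta},
\]
with $C$ independent of $\delta$.
\end{lem}
\begin{proof}
The fibre of $\Lambda T^{*0,1}\otimes\mathcal K$ is the exterior algebra of a Hermitian space of dimension $d+N$. Its endomorphisms form a Clifford algebra, and the supertrace vanishes in Clifford degree less than $2(d+N)$. We give degree $0$ to the endomorphisms of $E$. The operator $\alpha$ has degree at most $2$.

Take normal coordinates at $x$, dilated by $t^{-1/2}$, and trivialize the bundles by radial parallel transport. Taylor expansion of the Weitzenb\"ock formula gives
\[
tD^2=\Box_0+v^2V^2(x)+\sum\nolimits_{j\geq1}t^{j/2}\mathcal O_j.
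\]
Here $\Box_0$ is the flat Laplacian, and the coefficients of $\mathcal O_j$ are polynomials of degree $O(j)$ in the coordinates, in $v$ and in $\sqrt t\,W(x)$, uniformly in $x$. Every $\mathcal O_j$ has Clifford degree at most $4$. The operator $\mathcal O_1$ comes only from $\nabla V$, from $\dd(V^2)$ and from $\ddc W$, so it has degree at most $2$. Thus $\mathcal O_j$ has degree at most $2j$ for all $j$.

Solving the heat equation order by order, we obtain for $|e|,|e'|\ll t^{-\delta}$
\begin{equation}\label{eq_parametrix}
K_t(\sqrt t\,e,\sqrt t\,e')\sim t^{-d}\exp\bigl(-|e-e'|^2-v^2V^2(x)\bigr)\sum\nolimits_{j\geq0}t^{j/2}p_j(e,e').
\end{equation}
The $p_j$ are polynomials of size $O(t^{-Cj\delta})$ and of Clifford degree at most $2j$. A sufficiently long partial sum is correct up to any prescribed power of $t$. This follows from Duhamel's formula, the bound $\|e^{-tD^2}\|\leq1$ and \eqref{eq_elliptic}.

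In this trivialization, $\gamma^{-1}$ acts unitarily on $E$, and on the exterior algebra through a unitary map with eigenvalues $\zeta_1,\dots,\zeta_{d+N}$. By Lemma \ref{lem_count} and because $M\mid w$, at least $d_\sigma+N$ of these are $1+O(\ell)$. The action is $\prod_i(1+(\zeta_i-1)\mathsf m_i)$, where the $\mathsf m_i$ are number operators of degree $2$. It is therefore a sum of terms of degree at most $2(d-d_\sigma+m)$ and size $O(\ell^m)$, with $m\geq0$. The product of such a term with $\alpha p_j$ has supertrace zero unless $j+m\geq d_\sigma+N-1$. This proves the claim.
\end{proof}

Let $\Theta_\sigma=\Td_\sigma(TX)\ch_\sigma(E)$ be the equivariant Chern--Weil form on $X_\sigma$. Let $\beta_{r,v}$ be the form $\Str(\sfp\exp(-(\nabla^{\mathcal K}+vV)^2))$, with its component of degree $2j$ divided by $(2\pi i)^j$. In particular,
\[
\beta_{r,0}=Ne^{\kappa_r}(e^{\kappa_r}-1)^{N-1}.
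\]
Let $\chi$ be a cut-off function that equals $1$ near $Z$ and is supported in a small neighbourhood of $Z$.

\begin{prop}\label{prop_heat}
Let $\psi=1-\chi$, or let $u=0$ and $\psi\in\{1,\eta\}$. Uniformly in $r$ and in $v\leq t^{-\delta}$, we have as $t\to0$
\[
\Str\bigl(\psi\,\sfp\,e^{-tD^2}\bigr)=\sum_\sigma\int_{X_\sigma}\psi\,\beta_{r,v}\wedge\Theta_\sigma+O(t^\delta).
\]
For $u=0$, the function $\Str(\sfq\,e^{-tD^2})$ is a polynomial in $t^{-1/2}$ up to $O(t^\delta)$. In particular, $T(\xi)$ is defined.
\end{prop}
\begin{proof}
By \eqref{eq_diag}, the region $R^b\geq t^{-1/2-\delta}$ contributes $O(t^\infty)$. On its complement, finite propagation speed and \eqref{eq_elliptic} give
\[
e^{-tD^2}(x,x)=\sum_{\gamma\in\Gamma/\{\pm1\},\ \dist(x,\gamma x)\leq\ell}\gamma^{-1}K_t(\gamma x,x)+O(t^\infty).
\]
We apply Lemmas \ref{lem_count} and \ref{lem_cancel} to the elements of infinite order. Those with $\sigma=\pm1$ contribute $O(t^{(N-1-d+g)/2-C\delta})$, and the others contribute $O(t^{(N-d_\sigma)/2-C\delta})$. By \eqref{eq_dsigma} and the assumption $N\geq d-g+2$, both are $O(t^{1/2-C\delta})$.

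For a class $\sigma$ of finite order, unfold, use \eqref{eq_parametrix} centred on $\MH_g^\sigma$, and integrate in the normal directions. We obtain an expansion $\sum_jt^{j/2-d_\sigma}\int a_j$ with local densities $a_j$ on $X_\sigma$. Every factor $W$ is accompanied by a factor $t$, so
\[
|a_j|\ll(1+v)^{Cj}(1+W)^{j/2}(1+|\log R|).
\]
By the choice of $b$, the terms with $j>2d_\sigma$ contribute $O(t^{1/2-C\delta})$, and the remaining integrals may be extended to all of $X_\sigma$ with the same error. This proves the claim about $\sfq$. For $\sfp$, the local equivariant index theorem for superconnections (see \cite[Chapter 6]{bgv} and \cite{bismut}) states that $a_j=0$ for $j<2d_\sigma$, and that $a_{2d_\sigma}$ is the top-degree part of $\psi\,\beta_{r,v}\wedge\Theta_\sigma$.
\end{proof}

\begin{lem}\label{lem_single}
In case {\rm(a)}, the heat trace on $(0,q)$-forms with values in $E$ has an asymptotic expansion in powers of $t^{1/2}$. In particular, $T(k,\varrho)$ is defined.
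\end{lem}
\begin{proof}
As in \cite{mm}, we use the trace formula. By finite propagation speed and \eqref{eq_diag}, we may replace the traced heat kernel by a function $h_t$ on $\Sp_{2g}(\mathbb R)$ supported within distance $\ell$ of the maximal compact subgroup, at a cost of $O(t^\infty)$. The test function $\phi$ at the finite places is the character of $\varrho$ on $\Sp_{2g}(\widehat\MZ)$, extended by zero. By cuspidality, $\int\phi(xny)\,\dd n=0$ for integration over any non-trivial unipotent radical.

The trace is therefore Arthur's distribution $J(h_t\otimes\phi)$. Its fine geometric expansion \cite[Section 19]{arthur} is a fixed finite linear combination of weighted orbital integrals. Since all proper constant terms of $\phi$ vanish, the splitting formula \cite[Section 18]{arthur} leaves only terms whose weight sits at the finite places. So the trace is a fixed finite linear combination of ordinary orbital integrals of $h_t$.

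For small $t$, only orbits with elliptic semisimple part $\sigma$ matter. Such an orbital integral is an integral over the normal space of $\MH_g^\sigma$ and over a nilpotent orbit of the centralizer. On the support of $h_t$ both variables are $O(\ell)$, as in Lemma \ref{lem_count}. The measure on the nilpotent orbit is locally finite and homogeneous \cite{rao}. Dilating both variables by $t^{-1/2}$ and inserting \eqref{eq_parametrix} gives the expansion.
\end{proof}

\section{A formula for the Quillen metric}
In this section, we compare $X$ with a compact manifold that agrees with it near $Z$.

Blowing up $X^*$ away from $Z$, we obtain a smooth projective variety $X'$ with a vector bundle $E'$ that agrees with $E$ near $Z$. Choose smooth metrics on $X'$ and $E'$ that agree with the given ones near the support of $\chi$. For the K\"ahler form, we take $\kappa_0/w$ plus a small multiple of a curvature form of a relatively ample bundle that vanishes there. On $X'$, the bundle $L$ carries the metric $\|\cdot\|_0$. Objects on $X'$ are marked by a prime. The estimates of Section 4 hold on $X'$ as well, with the single form $\Theta'=\Td(TX')\ch(E')$.

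Away from $Z$, put $\iota=(F\wedge)^*/V^2$ and $h_u=\iota\,(u+[\bar\partial,\iota])^{-1}$, the inverse being a finite geometric series. This bundle map contracts $\bar\partial+uF\wedge$. Hence
\[
\Psi=1-[\bar\partial+uF\wedge,(1-\chi)h_u]=\chi+\bar\partial\chi\wedge h_u
\]
is a chain map, homotopic to the identity, whose values are supported near $Z$. The same holds on $X'$. Thus $\Psi$ identifies the cohomology of $(\mathcal S,\bar\partial+F\wedge)$ with that of the corresponding complex on $X'$, which is $H^*(Z,E\otimes L^N)$. Filtering by $\sfp$, we obtain isomorphisms
\begin{equation}\label{eq_lines}
\det H(\xi)\cong\det H^*(Z,E\otimes L^N)\cong\det H(\xi').
\end{equation}

We recall two facts from \cite[Sections 3 and 4]{bgs2}, applied on $\MP^n$. First, the Euler--Green form $\mathbf g$ of $F$ satisfies $\ddc\mathbf g+\delta_Z=\kappa_0^N$, and together with the zero scheme of $F$ it represents $\widehat c_1(L,\|\cdot\|_0)^N$. Second, the Bott--Chern current of $\mathcal K$, which away from $Z$ is
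\begin{equation}\label{eq_bc}
\frac{\dd}{\dd s}\Big|_{s=0}\frac2{\Gamma(s)}\int_0^\infty\beta_{0,v}\,v^{2s-1}\dd v,
\end{equation}
equals $\mathbf G_0=\mathbf g\wedge((e^{\kappa_0}-1)/\kappa_0)^N$ up to $\partial$ and $\bar\partial$ of currents that are smooth away from $\{F=0\}$. The counterpart of $\mathbf G_0$ for the Petersson metric is
\[
\mathbf G=\mathbf G_0-\eta\int_0^1\beta_{r,0}\,\dd r.
\]

\begin{thm}\label{thm_complex}
In both cases {\rm(a)} and {\rm(b)}, for all $k$ and all $d-g+2\leq N\leq d$, we have under \eqref{eq_lines}
\[
\log\|\cdot\|_Q^2+\sum_\sigma\int_{X_\sigma}\mathbf G\wedge\Theta_\sigma=\log\|\cdot\|_{Q'}^2+\int_{X'}\mathbf G_0\wedge\Theta'.
\]
\end{thm}

The theorem of Bismut and Lebeau \cite{bl} expresses the right-hand side by the Quillen metric of $Z$ and integrals over $Z$. So their formula holds on $X$, with the usual orbifold terms and nothing else. If $N=d$ and $E$ has rank one, it states that the right-hand side equals
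\begin{equation}\label{eq_bl}
\log\|\cdot\|_Z^2-\sum_{z\in Z}\log\|J(z)\|,\qquad J=\dd F_1\wedge\dots\wedge\dd F_d,
\end{equation}
where $\|\cdot\|_Z$ comes from the orthogonal sum of the fibres of $E\otimes L^d$ over $Z$.

\begin{proof}
Fix a non-zero element $s$ of the line \eqref{eq_lines}. We consider $\mathcal S$ with the differential $\bar\partial$ and the parameter $r$. We also consider it with the differential $\bar\partial+F\wedge$ and with the squared norm for $r=0$ multiplied by $u^{2\sfp}$; conjugation by $u^{\sfp}$ turns this differential into $\bar\partial+uF\wedge$. In both situations put $\theta(t)=\Str(\sfn\,e^{-tD^2})$ and
\[
q(t)=\log\|s\|^2_{L^2}-\int_t^\infty\bigl(\theta(t')-\theta(\infty)\bigr)\frac{\dd t'}{t'}+\theta(\infty)(\log t+\gamma_0),
\]
where $\gamma_0$ is Euler's constant. We use three standard properties of $q$, cf.\ \cite{bgs1}. Their proofs use only Hodge theory on $\mathcal S$ and the trace class property, which Lemma \ref{lem_decay} provides.

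\begin{itemize}
\item[(i)] If the squared norm varies with logarithmic derivative $\alpha$, then $\theta$ has derivative $t\partial_t\Str(\alpha e^{-tD^2})$. Hence $q(t)$ has derivative $\Str(\alpha e^{-tD^2})$.
\item[(ii)] For $u=0$, expand $q(t)$ at $t=0$ in powers of $t$ and $\log t+\gamma_0$. The constant term is the logarithm of the squared Quillen norm of $s$.
\item[(iii)] Let $\|\cdot\|_\Lambda$ be the metric on the determinant of the finite-dimensional subcomplex $\{D^2\leq\Lambda\}$. Then $q(t)=\log\|s\|_\Lambda^2-\Str(\sfn\,\varphi(D^2))$. Here $\varphi(\mu)=\int_t^\infty e^{-t'\mu}\dd t'/t'$ for $\mu>\Lambda$, while on $[0,\Lambda]$ one adds $\log\mu$, which gives a smooth function.
\end{itemize}

By (i) with $\alpha=\eta\,\sfp$, by (ii), and by Proposition \ref{prop_heat}, passing from $r=0$ to $r=1$ increases $\log\|s\|_Q^2$ by $\sum_\sigma\int_0^1\int\eta\,\beta_{r,0}\wedge\Theta_\sigma\,\dd r$. It therefore suffices to prove the theorem for $r=0$, with $\mathbf G_0$ in place of $\mathbf G$. We now write $q(t,u)$, and we put $S(t,u)=\Str(\sfp\,e^{-tD^2})$. By (i),
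\begin{equation}\label{eq_du}
u\,\partial_uq(t,u)=2S(t,u).
\end{equation}
The number $S_0=S(t,0)$ is a combination of indices and does not depend on $t$.

\emph{The limit $u\to0$.} By the homological perturbation lemma, the $\bar\partial$-harmonic forms carry a differential and a quasi-isomorphism to $(\mathcal S,\bar\partial+uF\wedge)$. Both are polynomial in $u$, and at $u=0$ the map is the inclusion. This map induces the first isomorphism in \eqref{eq_lines}. Take $\Lambda>0$ below the first positive eigenvalue at $u=0$. Projecting to $\{D^2\leq\Lambda\}$, we get an isomorphism of complexes that tends to an isometry. By (iii), and taking the conjugation by $u^\sfp$ into account,
\begin{equation}\label{eq_zero}
q(t,u)=q(t,0)+2S_0\log u+o(1).
\end{equation}
The same holds on $X'$.

\emph{The limit $u\to\infty$.} We claim that for fixed $t\leq1$
\begin{equation}\label{eq_infty}
q(t,u)-q'(t,u)\longrightarrow0.
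\end{equation}
By \eqref{eq_diag}, the number of eigenvalues of $D^2$ up to $\mu$ is $O((u+\mu)^C)$. So the eigenvalues above $u/2$ are negligible in (iii). Let $f$ be a normalized eigenform of $D$ with eigenvalue $m$, where $m^2\leq u$. By \eqref{eq_agmon}, the norms of $(1-\chi)f$, $\Psi f-\chi f$ and $(D'-m)\chi f$ are $O(u^{-\infty})$. The same holds with $X$ and $X'$ exchanged. By the min-max principle, the eigenvalues of $D^2$ and $D'^2$ up to $u/2$ agree in each degree up to $O(u^{-\infty})$.

Choose $\Lambda\in[1,2]$ at distance at least $u^{-C}$ from both spectra. Then $\Psi$, followed by the spectral projection, is an isomorphism of complexes $\{D^2\leq\Lambda\}\to\{D'^2\leq\Lambda\}$. It is isometric up to $O(u^{-\infty})$, and it induces our identification of the cohomology groups. Now (iii) gives \eqref{eq_infty}.

\emph{The limit $t\to0$.} For every $A$, we have
\begin{equation}\label{eq_near}
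\Str(\chi\,\sfp\,e^{-tD^2})-\Str(\chi\,\sfp\,e^{-tD'^2})\ll t^A(1+u)^{-A}.
\end{equation}
For $u\leq1/t$, this follows from finite propagation speed and \eqref{eq_diag}. For $u\geq1/t$, take a slightly larger cut-off function $\chi_1$. Duhamel's formula expresses the difference through
\[
\int_0^te^{-(t-t')D^2}[D^2,\chi_1]e^{-t'D'^2}\dd t'.
\]
The commutator is supported away from $Z$, and one of the two times is at least $t/2$. By \eqref{eq_agmon} and \eqref{eq_diag}, the trace norm is $O(u^C(u\sqrt t)^{-j})$ for every $j$. This proves \eqref{eq_near}.

Define
\[
I(v)=\sum_\sigma\int_{X_\sigma}(1-\chi)\beta_{0,v}\wedge\Theta_\sigma-\int_{X'}(1-\chi)\beta_{0,v}\wedge\Theta'.
\]
This function is smooth and $O(e^{-cv^2})$. By \eqref{eq_near} and Proposition \ref{prop_heat}, we have $S-S'=I(v)+O(t^\delta)$ for $v\leq t^{-\delta}$. In particular, $S_0-S_0'=I(0)$. For $v\geq t^{-\delta}$, the bounds \eqref{eq_near} and \eqref{eq_diag} give $S-S'=O(t/v)$. For $u\leq1$, Duhamel's formula gives $S-S'=I(0)+O(ut^{-C})$.

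Now integrate \eqref{eq_du} over $0<u<\infty$, using \eqref{eq_zero} and \eqref{eq_infty}. The three estimates yield
\[
q(t,0)-q'(t,0)=-2\int_0^1\bigl(I(v)-I(0)\bigr)\frac{\dd v}v-2\int_1^\infty I(v)\frac{\dd v}v+I(0)\log t+O(t^\delta|\log t|).
\]
By (ii), we conclude that
\[
\log\|s\|_Q^2-\log\|s\|_{Q'}^2=-\frac{\dd}{\dd z}\Big|_{z=0}\frac2{\Gamma(z)}\int_0^\infty I(v)v^{2z-1}\dd v.
\]
This is the assertion with the current \eqref{eq_bc} in place of $\mathbf G_0$. Smooth forms on $\MP^n$ are bounded on $X$, so Stokes' theorem lets us replace that current by $\mathbf G_0$.
\end{proof}

\section{An explicit Riemann--Roch formula}
We now take $N=d$, with $w$ and $F$ as in Lemma \ref{lem_forms}. Let either $\varrho=1$ and $gk$ be even, or $g=2$ and $\varrho=\nu$. We write $\widehat\chi_W(k,\varrho)$ for the analogue of $\widehat\chi(k,\varrho)$ with the weight $e^W$ in the $L^2$-product.

\begin{prop}\label{prop_rr}
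Let $k$ be large and, in case {\rm(b)}, let $\eps$ be small in terms of $k$. Then
\begin{multline*}
\Delta_w^d\widehat\chi_W(k,\varrho)+\frac12T(\xi)\\
=w^d\Bigl(\Bigl(k+\frac{dw-g-1}2\Bigr)\hvol g-\frac{d-g}4\vol(\Ab_g)\log2-\frac12\int_XW\lambda^d+\mathsf e\Bigr).
\end{multline*}
Here $\mathsf e=0$ for $g\geq3$. For $g=2$ we have $\mathsf e=\frac14(-1)^k(h(\mathcal H_1)\pm h(\mathcal H_4))$, with the sign $+$ for $\varrho=1$ and $-$ for $\varrho=\nu$.
\end{prop}
\begin{proof}
The integral cusp forms of the weights $k+jw$ define a coherent sheaf $\mathcal E$ on $\mathcal X$. If $\varrho=1$, it equals $\omega^k$ on $\mathcal U$. If $\varrho=\nu$, it equals $\chi_5\,\omega^{k-5}$ there, because $\chi_{10}$ is invertible on $\mathcal U$. In both cases $\mathcal E^{\otimes2}=\omega^{2k}$ on $\mathcal U$, compatibly with the Petersson metrics.

The complex $\mathcal E\otimes\mathcal K$ resolves $\mathcal E\otimes L^d|_{\mathcal Z}$. By Serre's vanishing theorem, for large $k$ the Koszul complex of lattices of cusp forms resolves $H^0(\mathcal Z,\mathcal E\otimes L^d)$. By Lemma \ref{lem_confine}, the left-hand side of the proposition is therefore the arithmetic degree of $\det H^0(\mathcal Z,\mathcal E\otimes L^d)$ for the metric $\|\cdot\|_Q$. For the metric $\|\cdot\|_Z$, the degree is
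\[
(k+dw)h(\mathcal Z)-\frac12\sum_{z\in Z}W(z)-\frac12\log|\operatorname{disc}\mathcal Z|.
\]
The different of the complete intersection $\mathcal Z$ is generated by the section $J$ of $\Omega^d\otimes L^d$. So \eqref{eq_ks} gives
\[
\log|\operatorname{disc}\mathcal Z|=(g+1+dw)h(\mathcal Z)+\frac{d-g}2\,\#Z\log2+\sum_{z\in Z}\log\|J(z)\|,
\]
where $\#Z=w^d\vol(\Ab_g)$. By Theorem \ref{thm_complex} and \eqref{eq_bl}, the terms with $J$ cancel, and the left-hand side of the proposition equals
\begin{equation}\label{eq_sum}
\Bigl(k+\frac{dw-g-1}2\Bigr)h(\mathcal Z)-\frac12\sum_{z\in Z}W(z)-\frac{d-g}4\,\#Z\log2+\frac12\sum_\sigma\int_{X_\sigma}\mathbf G\wedge\Theta_\sigma.
\end{equation}

The components of $\mathbf G$ of bidegrees $(d-1,d-1)$ and $(d,d)$ are
\[
\mathbf G^{-}=\mathbf g-d\,\eta\int_0^1\kappa_r^{d-1}\dd r,\qquad
\mathbf G^{+}=\frac d2\Bigl(\mathbf g\wedge\kappa_0-(d+1)\,\eta\int_0^1\kappa_r^d\,\dd r\Bigr),
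\]
and $\ddc\mathbf G^-+\delta_Z=\kappa_1^d$. Moreover, $\Theta_1=1+(k-\frac{g+1}2)\lambda-\ddc W+\cdots$. Stokes' theorem and \eqref{eq_height} give
\begin{align*}
h(\mathcal Z)+\frac12\int_X\mathbf G^-\wedge\lambda&=w^d\,\hvol g,\\
\frac{dw}2h(\mathcal Z)+\frac12\int_X\mathbf G^+&=\frac d2\,w^{d+1}\hvol g,\\
\sum_{z\in Z}W(z)+\int_X\mathbf G^-\wedge\ddc W&=w^d\int_XW\lambda^d.
\end{align*}
Inserting these into \eqref{eq_sum} accounts for all terms except $\mathsf e$.

A class $\sigma\neq1$ contributes only if $d_\sigma=d-1$. By \eqref{eq_dsigma}, this forces $g=2$, and then $\sigma$ is the reflection in $H_1$ or in $H_4$. The generic stabilizer of $X_\sigma$ has order $2$, and the constant term of $\Theta_\sigma$ is $\frac12(-1)^k\varrho(\sigma)$. The form $\chi_5$ is odd in $\tau_{12}$ and symmetric in $\tau_{11},\tau_{22}$. Hence $\nu(\sigma)=1$ for $H_1$ and $\nu(\sigma)=-1$ for $H_4$. Finally, $\mathcal H_j$ does not meet $\mathcal Z$, so \eqref{eq_height} gives $\frac12\int_{H_j}\mathbf G^-=w^3h(\mathcal H_j)$. The two classes thus contribute $w^3\mathsf e$.
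\end{proof}

\begin{mthm}\label{thm_main}
Let $w$ be as in Lemma \ref{lem_forms}.
\begin{itemize}
\item[(i)] Formula \eqref{eq_jvp} holds with $c_2=c_3=0$.
\item[(ii)] Let $g=2$. There are real numbers $a_0,a_1,a_2$, depending only on $k$ modulo $w$, such that the identity \eqref{eq_main} holds for all sufficiently large $k$.
\item[(iii)] Let $g\geq2$, and let $k$ be sufficiently large with $gk$ even. The analytic torsion of $\omega^k\otimes(\omega^w-1)^d$ for the weight $\exp(\eps R^b)$ has a limit $T_k$ as $\eps\to0$, and
\[
\Delta_w^d\widehat\chi(k,1)+\frac12T_k=w^d\Bigl(\Bigl(k+\frac{dw-g-1}2\Bigr)\hvol g-\frac{g(g-1)}8\vol(\Ab_g)\log2+\mathsf e\Bigr).
\]
Here $\mathsf e=0$ for $g\geq3$, and $\mathsf e=(-1)^k(70\log2-210z_1-105)/5760$ for $g=2$.
\end{itemize}
\end{mthm}
\begin{proof}
Part (i) is contained in Proposition \ref{prop_heights}, which also gives
\begin{align*}
1440\bigl(h(\mathcal H_1)-h(\mathcal H_4)\bigr)&=150z_1+75-70\log2,\\
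1440\bigl(h(\mathcal H_1)+h(\mathcal H_4)\bigr)&=70\log2-210z_1-105.
\end{align*}
For (ii), apply Proposition \ref{prop_rr} with $\varrho=\nu$ and $W=0$. By Lemma \ref{lem_single}, we have $T(\xi)=\Delta_w^3T(k,\nu)$. So for large $k$ the operator $\Delta_w^3$ annihilates
\[
\widehat\chi(k,\nu)+\frac12T(k,\nu)-\frac{\hvol2}{24}\Bigl(k-\frac32\Bigr)^4-\frac{k^3}{24}\Bigl((-1)^k\bigl(h(\mathcal H_1)-h(\mathcal H_4)\bigr)-\frac{\log2}{1440}\Bigr).
\]
This function is therefore a polynomial of degree at most $2$ on each residue class modulo $w$, which is \eqref{eq_main}.

For (iii), apply Proposition \ref{prop_rr} with $\varrho=1$ and let $\eps\to0$. By dominated convergence, $\widehat\chi_W\to\widehat\chi$ and $\int_XW\lambda^d\to0$. Hence $T(\xi)$ converges, and its limit satisfies the stated identity.
\end{proof}

\end{document}
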